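\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\cross}{\operatorname{cr}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\skp}[1]{\langle #1\rangle}

\title{An area law up to logarithmic factors for ground states\\
of the Bose--Hubbard model without a spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

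\begin{document}
\maketitle

\begin{abstract}
The von Neumann entanglement entropy of the ground state of the repulsive
Bose--Hubbard model is estimated in arbitrary dimension $d$, with no assumption
on the spectral gap. For every interaction strength and almost every chemical
potential, we show that a cube of side length $\ell$ has entropy
$O(\ell^{d-1}\log^3\ell)$ in the thermodynamic limit. The only chemical
potentials excluded are those at which the compressibility is infinite.
\end{abstract}

\section{Introduction}

The Bose--Hubbard model is the standard lattice model of an interacting Bose gas,
\cite{FWGF}. Its ground state is a Mott insulator for some values of the
parameters and is expected to be a gapless superfluid for the others. In both
regimes, the entanglement entropy of a region of diameter $\ell$ is believed to
grow like the surface area $\ell^{d-1}$, with a logarithmic correction for $d=1$,
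rather than like the volume $\ell^d$. Such \emph{area laws} say that the
coefficient matrix of the ground state has a much smaller numerical rank than a
generic matrix of its size, and they are the usual justification of tensor
network methods, \cite{ECP}. For superfluids, the evidence comes from Bogoliubov
theory, \cite{FR}, and from Monte Carlo computations, \cite{HRMD}.

Most rigorous area laws rest on a spectral gap. The first general result is due
to Hastings \cite{Hastings} and concerns spin chains. Gapped chains of interacting
bosons are treated in \cite{KK}, and a proof for gapped two-dimensional spin
systems has recently been given in \cite{OpenAI}. Without a gap, even translation
invariant chains can have extensive entropy, \cite{Irani}, so that some structure
of the model has to be used. Quadratic bosonic Hamiltonians can be analyzed
through their covariance matrices, \cite{CEPD,CEP}. For interacting systems,
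\cite{BC,GA} bound the entanglement in terms of thermodynamic quantities. For
example, by \cite{BC}, a specific heat of order $T^\gamma$ at low temperatures $T$
gives the bound $O(\ell^{d-1+1/(\gamma+1)})$; this behavior of the specific heat
is a hypothesis there. Gibbs states of the Bose--Hubbard model obey an area law
for the mutual information, \cite{LS}, but the constant diverges as the
temperature tends to zero.

To our knowledge, it has remained open whether the ground state of the
Bose--Hubbard model satisfies an area law in the absence of a gap, even up to
logarithmic factors and even for $d=1$. We prove such a bound. The ground state
is positive in the occupation basis, but this is not sufficient: a positive vector
can have bounded second R\'enyi entropy and extensive von Neumann entropy,
\cite{GF}. We use instead the positivity of the path integral in imaginary time.
An interpolation argument bounds the von Neumann entropy by a \emph{classical}
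mutual information, namely that between the present configuration and the past
history on the boundary of the region. To estimate it, we take two independent
copies of the system and decompose their superposition into curves along which
the copies can be exchanged. The information is then controlled by the number of
long curves, and this number is controlled by the compressibility.

Exchanging replicas is a familiar way to compute R\'enyi entropies, \cite{HGKM}.
Our curves are modeled on the loop representations of quantum spin systems in
\cite{Toth,AN,Ueltschi}; in particular, the links of Section~\ref{sec:loops} are
of the type introduced in \cite{AN}.

Section~\ref{sec:main} describes the model and states the results. They fall
short of the strict area law in two respects: the bound contains a factor
$\log^3\ell$, which we do not expect to be sharp, and a Lebesgue null set of
chemical potentials is not covered. The reduction to classical information is the
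subject of Section~\ref{sec:information}. Section~\ref{sec:loops} constructs the
curves, and Section~\ref{sec:crossing} counts the long ones and carries out the
exchange. The proofs are completed in Section~\ref{sec:proof}.

\medskip
We write $a\lesssim b$ if $a\le Cb$ with a constant $C$ that depends only on the
dimension $d$, the interaction strength $U$, and an upper bound for $|\mu|$, where
$\mu$ is the chemical potential. Distances are measured in the maximum norm.
Mutual information is denoted by $I(\cdot\,;\cdot)$ and Shannon entropy by
$\Ent(\cdot)$; for their standard properties we refer to \cite{Gray}.

\section{Main results}\label{sec:main}

\subsection{Model problem}
Let $d\ge1$, $L\ge3$, and $\Lambda:=(\Z/L\Z)^d$. On the bosonic Fock space $\CF$
over $\ell^2(\Lambda)$, let $a_x^*$, $a_x$ be the creation and annihilation
operators, $n_x:=a_x^*a_x$, and $\CN:=\sum_xn_x$. For $U>0$, the Bose--Hubbard
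Hamiltonian is
\begin{equation}
H:=-\sum_{x\sim y}a_y^*a_x+\frac U2\sum_{x\in\Lambda}n_x(n_x-1),
\end{equation}
where the first sum runs over ordered pairs of nearest neighbors. For $\mu\in\R$,
we define the pressure at zero temperature and a shifted Hamiltonian by
\begin{equation}\label{eq:K}
p_L(\mu):=-|\Lambda|^{-1}\inf\operatorname{spec}(H-\mu\CN),\qquad
K:=H-\mu\CN+|\Lambda|\,p_L(\mu)\ge0 .
\end{equation}
A \emph{ground state} is a unit vector $\Psi\in\ker K$ with a definite particle
number $N$. The hopping term is bounded below by $-2d\CN$, so that
\begin{equation}\label{eq:stability}
H-\mu\CN\ge\frac U2\sum_x(n_x^2-\rho_*n_x),\qquad \rho_*:=1+\frac{2(2d+|\mu|)}{U}.
\end{equation}
Hence, ground states exist. By the Perron--Frobenius theorem in the $N$-particle
sector, $\Psi$ is translation invariant and can be taken nonnegative in the
occupation basis. Its energy $\skp{\Psi,(H-\mu\CN)\Psi}$ is at most that of the
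vacuum, which is zero. Thus, \eqref{eq:stability} and the Cauchy--Schwarz
inequality give
\begin{equation}\label{eq:moments}
\skp{\Psi,n_x^2\Psi}\le\rho_*^2,\qquad N\le\rho_*|\Lambda| .
\end{equation}

\subsection{Compressibility}
The functions $p_L$ are convex and converge to a function $p$ as $L\to\infty$, see
Appendix~\ref{sec:appendix}. The derivative $p'$ is the density, and $p''$ is the
compressibility. We work with the difference quotients
\begin{align}
\kappa_L(\mu,\ell)&:=\sup_{1/\ell\le\theta\le3}
\frac{p_L(\mu+\theta)+p_L(\mu-\theta)-2p_L(\mu)}{\theta^2},\label{eq:kappaL}\\
\kappa(\mu)&:=\sup_{0<\theta\le3}
\frac{p(\mu+\theta)+p(\mu-\theta)-2p(\mu)}{\theta^2}.
\end{align}
Convexity alone implies $\kappa(\mu)<\infty$ for almost every $\mu$.

\subsection{Entanglement entropy}
For $A\subset\Lambda$, we regard $\Psi$ as a matrix $\Psi(X,Y)$, where $X$ and $Y$
are the occupation configurations in $A$ and in $\Lambda\setminus A$. If $s_j$ are
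its nonzero singular values, then the von Neumann entropy of $A$ is
\[
S_L(A):=-\sum_js_j^2\log s_j^2 .
\]
We denote by $\partial A$ the set of midpoints of the edges that join $A$ to its
complement.

\begin{definition}[admissible regions]\label{def:admissible}
Let $\ell\ge2$ be an integer and $M\ge1$. A set $A\subset\{x:|x|\le\ell\}$ is
\emph{$(\ell,M)$-admissible} if, for every integer $1\le r\le\ell$, the set
$\partial A$ can be covered by at most $M(\ell/r)^{d-1}$ cubes $\{x:|x-z|\le r\}$
centered at lattice points $z$.
\end{definition}

Boxes, Euclidean balls, and more generally the lattice points in dilates of a
bounded Lipschitz domain are admissible, with $\ell$ comparable to the diameter
and $M$ independent of $\ell$.

\subsection{Main result}
Our main estimate holds in finite volume and for all values of the parameters.

\begin{theorem}\label{thm:main}
Let $d\ge1$, $U>0$, and $\mu\in\R$. Let $A$ be $(\ell,M)$-admissible and
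$L\ge20\ell$. Then, every ground state satisfies
\[
S_L(A)\le C\,M\,\bigl(1+\kappa_L(\mu,\ell)\bigr)\,\ell^{d-1}\log^3\ell .
\]
The constant $C$ depends only on $d$, $U$, and an upper bound for $|\mu|$.
\end{theorem}

\begin{corollary}[area law]\label{cor:main}
Let $d\ge1$ and $U>0$.
\begin{enumerate}[(i)]
\item For every $\mu$ with $\kappa(\mu)<\infty$, and hence for almost every
$\mu\in\R$, all $(\ell,M)$-admissible regions satisfy
\[
\limsup_{L\to\infty}S_L(A)\le C\,M\,(1+\kappa(\mu))\,\ell^{d-1}\log^3\ell .
\]
The same bound holds in every infinite-volume limit of the ground states.
\item For every bounded interval $\mathcal I$ there is a constant
$C'=C'(d,U,\mathcal I)$ with the following property. For all $L$ and $\lambda\ge1$,
and for all $\mu\in\mathcal I$ outside a set of measure at most $C'/\lambda$, the
bound $S_L(A)\le C'\lambda M\ell^{d-1}\log^3\ell$ holds simultaneously for all
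$(\ell,M)$-admissible $A$ with $\ell\le L/20$.
\end{enumerate}
\end{corollary}

\begin{remark}
By subadditivity of the entropy, part (ii) extends to larger regions such as half
of the torus. By Markov's inequality, for $\delta\in(0,1)$ the singular values with
$s_j^2<e^{-S_L(A)/\delta}$ have total weight at most $\delta$. Therefore, $\Psi$ is
within distance $\sqrt\delta$ of a vector of Schmidt rank at most
$e^{S_L(A)/\delta}$.
\end{remark}

Until the end of the proof of Theorem~\ref{thm:main}, we fix $A$, $\ell$, $M$, $L$,
and $\Psi$ as in that theorem and abbreviate $\kappa:=\kappa_L(\mu,\ell)$ and
$T:=4\ell$. We may assume $N\ge1$.

\section{Entanglement entropy and classical information}\label{sec:information}

\subsection{An inequality for mixtures of nonnegative product vectors}
The proof of the next lemma uses Stein's interpolation method \cite{Stein},
differentiated at an endpoint as in \cite{Hirschman}.

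\begin{lemma}\label{lem:interpolation}
Let $\Psi$ be a finite matrix with Frobenius norm one and nonzero singular values
$s_j$. Suppose that
\begin{equation}\label{eq:mixture}
\Psi(X,Y)=\int\varphi_\gamma(X)\chi_\gamma(Y)\,m(d\gamma)
\end{equation}
with a $\sigma$-finite measure $m$ and measurable functions $\varphi,\chi\ge0$. Let
$(\Gamma,X,Y)$ be distributed according to
$\varphi_\gamma(X)\chi_\gamma(Y)\Psi(X,Y)\,m(d\gamma)$. Then,
\[
S:=-\sum_js_j^2\log s_j^2\le4\,I\bigl(\Gamma;(X,Y)\bigr).
\]
\end{lemma}

\begin{proof}
The pair $(X,Y)$ has the law $\Psi^2$. Let $\pi_1$, $\pi_2$ be its marginals, and
let $q$ be the density of $\Gamma$ with respect to $m$. We may discard zero rows
and columns of $\Psi$, and also the set $\{q=0\}$, which does not contribute to
\eqref{eq:mixture}.

\textbf{Step 1:} (an analytic family) Put
\begin{equation}\label{eq:ratio}
f_\gamma(X,Y):=\frac{\varphi_\gamma(X)\chi_\gamma(Y)}{q(\gamma)\sqrt{\pi_1(X)\pi_2(Y)}},
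\qquad
B_z(X,Y):=\sqrt{\pi_1(X)\pi_2(Y)}\int f_\gamma(X,Y)^z\,q(\gamma)\,m(d\gamma),
\end{equation}
with $0^z:=0$. The function $f$ is essentially bounded, since
$\varphi_\gamma\chi_\gamma\Psi\le q(\gamma)$ and since $f_\gamma(X,Y)=0$ for almost
every $\gamma$ if $\Psi(X,Y)=0$. Hence, $B_z$ is analytic for
$\operatorname{Re}z>0$, and it is bounded and continuous for
$0\le\operatorname{Re}z\le1$. Moreover, $B_1=\Psi$.

For $\operatorname{Re}z=1$, we have $|B_z|\le\Psi$ entrywise, so the Frobenius norm
of $B_z$ is at most one. For $\operatorname{Re}z=0$, we use that $f_\gamma$ is a
product of a function of $X$ and a function of $Y$. Thus, $B_z$ is an average of
matrices $uv^\top$ with $|u|\le\sqrt{\pi_1}$ and $|v|\le\sqrt{\pi_2}$ entrywise, so
its trace norm is at most one.

\textbf{Step 2:} (interpolation) Let $\Psi=\sum_js_ju_jv_j^\top$ be a real singular
value decomposition and $F(z):=\sum_js_j^z\,u_j^\top B_zv_j$. The matrix
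$\sum_js_j^zu_jv_j^\top$ has spectral norm one for $\operatorname{Re}z=0$ and
Frobenius norm one for $\operatorname{Re}z=1$. Step~1 and the three lines theorem
give $|F|\le1$ on the strip. As $F$ is real on $(0,1]$ and $F(1)=1$, we get
\[
0\le F'(1)=-\tfrac12S+\E\log f_\Gamma(X,Y).
\]
The conditional density of $\Gamma$ given $(X,Y)$ is
$\varphi_\gamma\chi_\gamma/\Psi$. Writing $f_\gamma$ as the product of
$\varphi_\gamma\chi_\gamma/(q\Psi)$ and $\Psi/\sqrt{\pi_1\pi_2}$, we conclude
\begin{equation}\label{eq:two-informations}
S\le2I\bigl(\Gamma;(X,Y)\bigr)+I(X;Y).
\end{equation}

\textbf{Step 3:} (estimate of $I(X;Y)$) Let $\Gamma'$ be a conditionally
independent copy of $\Gamma$ given $(X,Y)$. The joint density of
$(\Gamma,\Gamma',X,Y)$ is
$\varphi_\gamma(X)\varphi_{\gamma'}(X)\chi_\gamma(Y)\chi_{\gamma'}(Y)$, so $X$ and
$Y$ are independent given $(\Gamma,\Gamma')$. Data processing and the conditional
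independence of $\Gamma$ and $\Gamma'$ yield
\[
I(X;Y)\le I\bigl((\Gamma,\Gamma');(X,Y)\bigr)\le2I\bigl(\Gamma;(X,Y)\bigr).
\]
Together with \eqref{eq:two-informations}, this is the assertion.
\end{proof}

\subsection{World lines}\label{sec:worldlines}
Write $K=V-\sum_{x\sim y}a_y^*a_x$, where $V$ is diagonal in the occupation basis.
All our expansions take place in sectors of bounded particle number, so they
converge absolutely. The Dyson expansion of $1=\skp{\Psi,e^{-TK}\Psi}$ in the
hopping terms defines a probability measure $\mathsf P$ on \emph{histories}
$\omega$. A history consists of an initial configuration $n(-T)$ and hops
$x_i\to y_i$ at times $-T<t_1<\dots<t_j<0$, which together determine the
configurations $n(t)$. Its density with respect to $dt_1\cdots dt_j$ is
\begin{equation}\label{eq:worldline}
\bigl\langle\Psi\big|\,e^{t_jV}a_{y_j}^*a_{x_j}e^{-(t_j-t_{j-1})V}\cdots
a_{y_1}^*a_{x_1}e^{-(t_1+T)V}\big|n(-T)\bigr\rangle\,\Psi(n(-T)).
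\end{equation}
The \emph{boundary history} $\Gamma(\omega)$ consists of the restriction of
$n(-\ell)$ to $A$ and the list of all hops across $\partial A$ during $(-\ell,0)$,
with their times and directions.

\begin{lemma}\label{lem:reduction}
Under $\mathsf P$, we have $S_L(A)\le4\,I(\Gamma;n(0))$.
\end{lemma}

\begin{proof}
Split $K=K_A+K_{A^c}-\sum'a_y^*a_x$, where $K_A$ and $K_{A^c}$ act in $A$ and in its
complement, and $\sum'$ contains the hops across $\partial A$. Each of these hops
is a product of an operator $b$ in $A$ and an operator $b'$ in the complement.
Expand $\Psi=e^{-\ell K}\Psi$ in these hops, and insert the occupation basis
$|X_0\rangle$ of $A$ at time $-\ell$. This gives \eqref{eq:mixture}, where $\gamma$
runs through the boundary histories and
\begin{align*}
\varphi_\gamma&=e^{t_jK_A}\,b_j\cdots b_1\,e^{-(t_1+\ell)K_A}\,|X_0\rangle,&
\chi_\gamma&=e^{t_jK_{A^c}}\,b_j'\cdots b_1'\,e^{-(t_1+\ell)K_{A^c}}\,\Psi(X_0,\cdot).
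\end{align*}
These vectors are nonnegative because $K_A$ and $K_{A^c}$ have nonpositive
off-diagonal entries. Summing \eqref{eq:worldline} over everything except $\Gamma$
and $n(0)=(X,Y)$, and using $e^{-(T-\ell)K}\Psi=\Psi$, we obtain the density
$\varphi_\gamma(X)\chi_\gamma(Y)\Psi(X,Y)$. Thus, Lemma~\ref{lem:interpolation}
applies.
\end{proof}

\section{A loop representation for two replicas}\label{sec:loops}

\subsection{Diagrams}
We describe two copies of the system by $2N$ labeled particles, each with a
position $x_i\in\Lambda$ and a \emph{color} $c_i\in\{+,-\}$. The functions in
$\ell^2((\Lambda\times\{+,-\})^{2N})$ that are invariant under permutations of the
labels form the \emph{symmetric subspace}. It is the part of $\CF\otimes\CF$ with
$2N$ particles in total, the basis vector $|n^+\rangle\otimes|n^-\rangle$ being the
normalized indicator function of the labeled configurations with these occupation
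numbers. In particular, $\Phi:=\Psi\otimes\Psi$ is a nonnegative function.

Let $h_i^{xy,c}$ move particle $i$ from $(x,c)$ to $(y,c)$, and define
\begin{align*}
q_{ij}^x&:=\ind\{x_i=x_j=x\}\cdot
\tfrac12\bigl(|{+-}\rangle+|{-+}\rangle\bigr)\bigl(\langle{+-}|+\langle{-+}|\bigr),\\
W&:=U\sum_{i<j}\ind\{x_i=x_j\}-2\mu N+2|\Lambda|\,p_L(\mu),\\
\CK&:=W-\sum_{i,c}\sum_{x\sim y}h_i^{xy,c}-U\sum_x\sum_{i<j}q_{ij}^x .
\end{align*}
The projection in the first line acts on the colors of the particles $i$ and $j$.
Note that $W$ does not depend on the colors.

\begin{lemma}\label{lem:algebra}
On the symmetric subspace, $\sum_ih_i^{xy,c}$ acts as $a_y^*a_x$ in the replica
$c$, and
\[
\sum_{i<j}q_{ij}^x=n_x^+n_x^-,\qquad
W-U\sum_x\sum_{i<j}q_{ij}^x=V\otimes1+1\otimes V,\qquad
\CK=K\otimes1+1\otimes K .
\]
\end{lemma}

\begin{proof}
The first assertion is second quantization. If $x_i=x_j$, then exchanging $c_i$ and
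$c_j$ is the same as exchanging the labels $i$ and $j$. Hence, on symmetric
functions, $q_{ij}^x$ acts as multiplication by $\ind\{x_i=x_j=x,\ c_i\ne c_j\}$.
These indicators sum to $n_x^+n_x^-$. The other identities follow from
$\binom{n^++n^-}2-n^+n^-=\binom{n^+}2+\binom{n^-}2$.
\end{proof}

We expand $1=\skp{\Phi,e^{-T\CK}\Phi}$ in the operators $h$ and $q$. The terms of
this expansion are described as follows.

\begin{definition}[shapes and diagrams]\label{def:diagram}
A \emph{shape} consists of $2N$ nearest neighbor trajectories $x_i(t)$,
$t\in[-T,0]$, called \emph{strands}, and finitely many \emph{links}. A link joins
two strands at a time at which they occupy the same site. A \emph{diagram} is a
shape together with a coloring of its strands. Colors change only at links, and
the two strands of a link have opposite colors both just before and just after it.
The \emph{weight} of a diagram is
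\begin{equation}\label{eq:weight}
\Phi\bigl(x(0),c(0)\bigr)\,\Phi\bigl(x(-T),c(-T)\bigr)\,
(U/2)^{\#\mathrm{links}}\exp\Bigl(-\int_{-T}^0W(x(t))\,dt\Bigr).
\end{equation}
\end{definition}

Weights are summed over the discrete data and integrated over the ordered times of
the hops and links. This gives a probability measure $\PP$ on diagrams, with
expectation $\E$. It is invariant under spatial translations and under the
simultaneous change of all colors. Almost surely, the times of the hops and links
are distinct and irrational.

We also need \emph{diagrams with defects}. Here, the color of a strand may in
addition change at finitely many points, called defects, either in the middle of a
hop or while the strand is at rest. A defect at time $-T$ or $0$ means that the
color inserted into $\Phi$ differs from the color of the strand. The weight is
again given by \eqref{eq:weight}.

Suppose that all defects are at rest, and order them by time and then by label.
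Their \emph{record} lists, for each defect, its time, its site, the new color, and
the occupation numbers $n^+$, $n^-$ of the site immediately before this defect. The
particles of the two colors trace out two histories $\omega^+$, $\omega^-$, in
which a particle is created or annihilated at each defect. We always read the final
configurations $n^\pm(0)$ after the defects at time $0$.

\begin{lemma}[factorization]\label{lem:factorization}
Under $\PP$, the histories $\omega^+$, $\omega^-$ are independent with law
$\mathsf P$. Furthermore, for a fixed record, the measure on pairs
$(\omega^+,\omega^-)$ induced by the weights of the diagrams with this record is
bounded by a product measure. The total mass of this product measure is at most
the product of the numbers $n^++n^-$ over the entries of the record.
\end{lemma}

\begin{proof}
Fix the initial occupation numbers and the times, edges, and colors of the hops. We
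sum over the labels and links. Between consecutive hops, this produces the
semigroup generated by $W-U\sum q_{ij}^x$, and at a hop it produces
$\sum_ih_i^{xy,c}$. These operators preserve the symmetric subspace, and by
Lemma~\ref{lem:algebra} they act there as tensor products. Without defects, the
result is the product of two densities \eqref{eq:worldline}.

For a defect at $x$ with new color $c$, we insert the projection onto the recorded
occupation numbers, followed by the sum over $i$ of the operators that move particle
$i$ from $(x,-c)$ to $(x,c)$. The expansion then contains every diagram with the
given record, and all its other terms are nonnegative. On the symmetric subspace,
the inserted operator is the tensor product of $a_x^*\ind\{n_x=n^c\}$ in the replica
$c$ and $a_x\ind\{n_x=n^{-c}\}$ in the replica $-c$. Hence, the measure factorizes
as before. The inserted operator has norm $\sqrt{(n^c+1)n^{-c}}\le n^++n^-$. The
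bound on the mass follows because $K\ge0$ on all of $\CF$.
\end{proof}

\subsection{Curves and their reversal}
Cut both strands at every link. Join the two ends that precede the link to each
other, and join the two ends that follow it to each other. This decomposes a shape
into disjoint \emph{curves}, each of which is closed or has its endpoints at the
times $-T$ or $0$. Orient the color $+$ forward in time and the color $-$ backward
in time. The rule of Definition~\ref{def:diagram} then says precisely that every
curve is consistently oriented.

\begin{definition}[nodes and segments]
The \emph{nodes} of a shape are its hops and the points of its strands at integer
times. A hop is located at the midpoint of its edge. A \emph{segment} is a portion
of a curve between two distinct nodes, including these nodes.
\end{definition}

Between consecutive nodes, a curve stays at one site and within a time interval of
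length one. Thus, up to and including the next node, it stays within space-time
distance $1$ of the previous node.

To \emph{reverse} a portion of a curve means to change all colors along it. The
rule at the links is preserved, and a defect appears at each of the two ends.
Reversing a closed curve creates no defect. In either case, the shape and the
arguments of $\Phi$ in \eqref{eq:weight} stay the same, so that \emph{reversal
preserves the weight}.

\subsection{A priori bounds}
Let $A^+:=\{x:|x|\le3\ell\}$. An \emph{event} is a link in $A^+$ or a hop with at
least one endpoint in $A^+$. Let $R$ be the number of events plus the numbers of
particles in $A^+$ at the times $-T$ and $0$. Let $g$ be the smallest distance
between two elements of the set consisting of $-T$, $0$, and the times of the
events.

\begin{lemma}\label{lem:apriori}
The expected number of hops along a given edge in a unit time interval is
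$\lesssim1$. Moreover, $\E R^2\lesssim\ell^{2d+2}$ and
$\PP(g<s)\lesssim\ell^{2d+2}s$ for all $s>0$.
\end{lemma}

\begin{proof}
By \eqref{eq:moments}, we have
$\|a_y^*a_x\Psi\|^2=\skp{\Psi,n_x(n_y+1)\Psi}\lesssim1$ and
$\|n_x^+n_x^-\Phi\|\le\rho_*^2$. The hops $x\to y$ of one color have intensity
$\skp{\Psi,a_y^*a_x\Psi}$, which gives the first claim.

Let $\mathcal B$ be the sum of the operators $h_i^{xy,c}$ and $Uq_{ij}^x$ that
correspond to events. It is self-adjoint, preserves the symmetric subspace, and
satisfies $\|\mathcal B\Phi\|\lesssim\ell^d$. By the Dyson expansion, the point
process of the event times has the one-point and two-point densities
\[
\skp{\Phi,\mathcal B\Phi}\lesssim\ell^d,\qquad
\skp{\mathcal B\Phi,e^{-|t-t'|\CK}\mathcal B\Phi}\lesssim\ell^{2d}.
\]
Integration over all times and \eqref{eq:moments} give the bound for $R$.
Integration over the times within $s$ of $\{-T,0\}$ and over the pairs with
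$|t-t'|<s$ gives the bound for $g$.
\end{proof}

\section{Long curves and the exchange of boundary histories}\label{sec:crossing}

\subsection{The crossing estimate}
For $z\in\Lambda$ and an integer $1\le r\le\ell$, define the space-time box
\[
Q(z,r):=\{(x,t):\ |x-z|\le4r,\ -4r\le t\le0\}.
\]
Let $\cross(z,r)$ be the largest number of pairwise disjoint segments that are
contained in $Q(z,r)$ and whose endpoints have distance at least $r$. This number
depends only on the shape.

The next lemma is the only place where the compressibility enters. Its proof uses
an exponential weight in the manner of \cite{CT}, with opposite signs in the two
replicas. The weight costs little energy, while every long segment can be reversed
so as to profit from it.

\begin{lemma}[crossing estimate]\label{lem:crossing}
For all $z\in\Lambda$ and all integers $1\le r\le\ell$, we have
\[
\E\cross(z,r)\lesssim(1+\kappa)\,r^{d-1}\log(2r).
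\]
\end{lemma}

\begin{proof}
Number the space-time coordinates by $\alpha\in\{0,\dots,d\}$, where $0$ stands for
time, and fix $\alpha$. Put
\begin{equation}\label{eq:parameters}
\theta:=\frac{3\log(2r)}{r}\in[1/\ell,3],\qquad\varepsilon:=r^{-2},
\qquad\text{so that}\qquad\varepsilon^2e^{2\theta r}=64r^2 .
\end{equation}

\textbf{Step 1:} (a tilted partition function) Consider diagrams that may have
defects at the nodes in the time window $[-4r,0]$, but nowhere else. For $\alpha=0$,
let $J:=\sum_i\int_{-4r}^0c_i(t)\,dt$. For $\alpha\ge1$, let $J$ be the sum of
$e_\alpha(c+c')/2$ over the hops in the window, where $e$ is the unit vector of the
hop and $c$, $c'$ are the colors before and after it. In both cases, a segment
without defects in the window contributes to $J$ its displacement in the direction
$\alpha$, measured along its orientation. Let $Z$ be the total weight of these
diagrams after multiplication by $\varepsilon^{\#\mathrm{defects}}e^{\theta J}$.

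Let $\sigma^1$ and $\sigma^3$ be the Pauli matrices that flip a color and multiply
by it, respectively. Define $\CK'$ by the following changes to $\CK$. For
$\alpha\ge1$, a hop by $e$ acts on the color of the hopping particle by
$\exp(\theta e_\alpha\sigma^3)+\varepsilon\sigma^1$. For $\alpha=0$, it acts by
$1+\varepsilon\sigma^1$, and $W$ is replaced by $W-\theta\sum_i\sigma_i^3$. With
$G:=\prod_i(1+\varepsilon\sigma_i^1)$, the Dyson expansion and $\CK\Phi=0$ show
\begin{equation}\label{eq:Z}
Z=\bigl\langle\Phi,\,G\,(e^{-\CK'}G)^{4r}\,\Phi\bigr\rangle .
\end{equation}

\textbf{Step 2:} (upper bound for $Z$) The operators in \eqref{eq:Z} preserve the
symmetric subspace, and we estimate them there. Let $\tau_e$ be the shift of one
particle by $e$. For $\alpha\ge1$, the Hermitian part of the modified hopping
operator of one particle is
$\sum_e\tau_e\otimes(\cosh(\theta e_\alpha)+\varepsilon\sigma^1)$, since
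$\tau_e^*=\tau_{-e}$. As $\CK\ge0$, we get
\[
\operatorname{Re}\CK'\ge-4N(\cosh\theta-1)-4dN\varepsilon .
\]
For $\alpha=0$, Lemma~\ref{lem:algebra}, \eqref{eq:K}, and \eqref{eq:kappaL} give
\[
\CK'\ge(K-\theta\CN)\otimes1+1\otimes(K+\theta\CN)-4dN\varepsilon
\ge-|\Lambda|\kappa\theta^2-4dN\varepsilon .
\]
A bound $\operatorname{Re}\CK'\ge-b$ implies $\|e^{-\CK'}\|\le e^b$. Together with
$\|G\|\le e^{2N\varepsilon}$ and $N\lesssim|\Lambda|$, this yields
\begin{equation}\label{eq:upper}
\log Z\lesssim r|\Lambda|\bigl(\varepsilon+(1+\kappa)\theta^2\bigr)
\lesssim(1+\kappa)\,|\Lambda|\,\frac{\log^2(2r)}{r}.
\end{equation}

\textbf{Step 3:} (lower bound for $Z$) Choose $\lfloor L/(9r)\rfloor^d$ pairwise
disjoint boxes $Q(z,r)$. In each of them, select a family of segments that realizes
$\cross(z,r)$, by a rule that depends only on the shape. Let $\CG_\alpha$ consist of
the selected segments whose displacement in the direction $\alpha$ has modulus at
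least $r$. For a diagram without defects, let $k_-$ be the number of segments in
$\CG_\alpha$ for which this displacement, measured along the orientation, is
negative.

Reverse an arbitrary subset of these $k_-$ segments. Each reversal preserves
\eqref{eq:weight}, creates two defects, and increases $J$ by at least $2r$. Since the
segments are disjoint and determined by the shape, the defects identify the subset
and hence the original diagram. Therefore, no term of $Z$ is obtained twice, and
\[
Z\ge\E\bigl[e^{\theta J}(1+\varepsilon^2e^{2\theta r})^{k_-}\bigr].
\]
The invariance of $\PP$ under the change of all colors gives $\E J=0$ and
$\E k_-=\frac12\E|\CG_\alpha|$. Jensen's inequality and \eqref{eq:parameters} lead to
\begin{equation}\label{eq:lower}
\log Z\ge\tfrac12\log(1+64r^2)\,\E|\CG_\alpha|\ge\log(2r)\,\E|\CG_\alpha| .
\end{equation}

\textbf{Step 4:} (conclusion) Every selected segment belongs to some $\CG_\alpha$. By
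translation invariance, \eqref{eq:upper}, and \eqref{eq:lower},
\[
\lfloor L/(9r)\rfloor^d\;\E\cross(z,r)\le\sum_{\alpha=0}^d\E|\CG_\alpha|
\lesssim(1+\kappa)\,L^d\,\frac{\log(2r)}r .
\]
Since $\lfloor L/(9r)\rfloor\ge L/(18r)$, the lemma follows.
\end{proof}

\subsection{Curves that meet the boundary history}
Call a node \emph{marked} if it is a hop across $\partial A$ during $(-\ell,0)$ or a
point of a strand in $A$ at time $-\ell$. Given the shape, the colors of the marked
nodes determine $\Gamma(\omega^+)$ and $\Gamma(\omega^-)$. Changing all these colors
interchanges the two boundary histories.

Cut the curves at all hops across $\partial A^+$, and call a resulting piece
\emph{marked} if it contains a marked node. A marked piece runs inside $A^+$. It is
either a closed curve or a segment, and in the latter case each of its endpoints is
a hop across $\partial A^+$ or lies at time $-T$ or $0$. Different marked pieces are
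disjoint, because a hop across $\partial A^+$ has only one side in $A^+$. Let $k$ be
the number of marked pieces that are not closed.

\begin{lemma}\label{lem:count}
We have $\E k\lesssim M(1+\kappa)\,\ell^{d-1}\log^2\ell$.
\end{lemma}

\begin{proof}
Choose a marked node $v$ on each of the $k$ pieces. We distinguish three cases.

\textbf{Case 1:} The node $v$ is a hop during $(-1,0)$. By Lemma~\ref{lem:apriori}
and Definition~\ref{def:admissible} with $r=1$, the expected number of such nodes is
$\lesssim|\partial A|\lesssim M\ell^{d-1}$.

\textbf{Case 2:} The node $v$ is a hop during $(-2r,-r]$, where $r<\ell$ is a power
of two. Its spatial distance from one of the $M(\ell/r)^{d-1}$ centers $z$ of
Definition~\ref{def:admissible} is at most $r$. The endpoints of the piece have
distance at least $r$ from $v$. Follow the piece from $v$ to the first node at
distance at least $r$. This segment stays within distance $r+1$ of $v$ and is
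therefore contained in $Q(z,r)$. Hence, at most $\cross(z,r)$ pieces belong to a
given pair $(z,r)$.

\textbf{Case 3:} The node $v$ lies in $A$ at time $-\ell$. The argument of Case~2
with $r=\ell$ and $z=0$ bounds the number of these pieces by $\cross(0,\ell)$.

By Lemma~\ref{lem:crossing}, Case~3 and each of the $O(\log\ell)$ scales in Case~2
contribute $\lesssim M(1+\kappa)\ell^{d-1}\log\ell$ to $\E k$.
\end{proof}

\subsection{The exchange}
Reversing the marked pieces gives each replica the boundary history of the other
one. The correlation between $\Gamma$ and $n(0)$ then becomes a correlation between
the replicas. By Lemma~\ref{lem:factorization}, it can be estimated in terms of the
defects alone.

\begin{lemma}\label{lem:exchange}
We have $I(\Gamma;n(0))\lesssim(1+\E k)\log\ell$.
\end{lemma}

\begin{proof}
\textbf{Step 1:} (construction) Let $j\ge0$ be the smallest integer with $2^{-j}<g$.
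If a marked piece ends at a hop across $\partial A^+$, we shorten it by moving this
endpoint along the piece to the first time in $2^{-j}\Z$. By the definition of $g$,
the removed part meets no further event. It lies at a site outside $A$ and contains
no marked node.

Now reverse all marked pieces, shortened in this way. We obtain a diagram of the same
weight with $2k$ defects. All of them are at rest, at sites of $A^+$ and at times in
$2^{-j}\Z$. Let $D$ consist of $j$ and the record of these defects; it takes
countably many values. The reversed set depends only on the shape, so the
transformation is injective.

Write $\Gamma^\pm:=\Gamma(\omega^\pm)$ and $n^\pm(0)$ for the data of the original
diagram. The transformation changes the colors of all marked nodes and does not
change the arguments of $\Phi$. Hence, the boundary histories and final
configurations of the two new replicas are
\[
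\xi^+:=(\Gamma^-,n^+(0)),\qquad\xi^-:=(\Gamma^+,n^-(0)).
\]
The pairs $(\Gamma^+,n^+(0))$ and $(\Gamma^-,n^-(0))$ are independent copies of
$(\Gamma,n(0))$. In particular, the two components of $\xi^+$ are independent, and so
are those of $\xi^-$. Consequently,
\begin{equation}\label{eq:double}
I(\xi^+;\xi^-)=2\,I(\Gamma;n(0)).
\end{equation}

\textbf{Step 2:} (conditioning on the defects) Let $b(D)$ be the product of the
numbers $n^++n^-$ over the record, and fix a value $D_0$ of positive probability. The
transformation is injective and preserves shapes and weights. By
Lemma~\ref{lem:factorization}, the law of $(\xi^+,\xi^-)$ given $D=D_0$ is therefore
at most $b(D_0)/\PP(D=D_0)$ times a product probability measure. Mutual information
is the smallest relative entropy with respect to a product probability measure.
Averaging over $D_0$, we get
\[
I(\xi^+;\xi^-\mid D)\le\Ent(D)+\E\log b(D).
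\]
The chain rule gives $I(\xi^+;\xi^-)\le\Ent(D)+I(\xi^+;\xi^-\mid D)$. No site of
$A^+$ ever holds more than $R$ particles, so $b(D)\le(1+R)^{2k}$. With
\eqref{eq:double}, we arrive at
\begin{equation}\label{eq:info-defects}
I(\Gamma;n(0))\le\Ent(D)+\E\bigl[k\log(1+R)\bigr].
\end{equation}

\textbf{Step 3:} (entropy of the record) Put $\Xi:=2+R+1/g$, so that
$j\lesssim\log\Xi$. We encode $j$ and $k$ in unary. For each defect, we then encode
one of $T2^j+1$ times, one of $|A^+|$ sites, a color, and two integers between $0$
and $R$, the latter by a prefix code of logarithmic length. Entropy is bounded by the
expected length of a prefix code. Thus, \eqref{eq:info-defects} implies
\begin{equation}\label{eq:code}
I(\Gamma;n(0))\lesssim\E\bigl[(1+k)(\log\ell+\log\Xi)\bigr].
\end{equation}
Let $u_0:=\ell^{4d+4}$. Lemma~\ref{lem:apriori} gives
$\PP(\Xi>u)\lesssim\ell^{2d+2}/u$ for $u\ge u_0$, and hence
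\[
\E\bigl[(\log^+(\Xi/u_0))^2\bigr]=\int_0^\infty2t\,\PP(\Xi>u_0e^t)\,dt
\lesssim\ell^{-2d-2}.
\]
Since $2k\le R$, we also have $\E(1+k)^2\lesssim\ell^{2d+2}$. By the Cauchy--Schwarz
inequality, $\E[(1+k)\log^+(\Xi/u_0)]\lesssim1$. It remains to insert
$\log\Xi\le(4d+4)\log\ell+\log^+(\Xi/u_0)$ into \eqref{eq:code}.
\end{proof}

\section{Proof of main results}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemmas~\ref{lem:reduction}, \ref{lem:exchange}, and \ref{lem:count}, applied in this
order, give
\[
S_L(A)\le4\,I(\Gamma;n(0))\lesssim(1+\E k)\log\ell
\lesssim M\bigl(1+\kappa_L(\mu,\ell)\bigr)\,\ell^{d-1}\log^3\ell .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By Lemma~\ref{lem:pressure}(i), we have
$\limsup_L\kappa_L(\mu,\ell)\le\kappa(\mu)$ for fixed $\ell$. Theorem~\ref{thm:main}
then gives the inequality in (i), and Lemma~\ref{lem:pressure}(ii) shows that
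$\kappa(\mu)$ is finite almost everywhere. By \eqref{eq:moments}, the expected number
of particles in $A$ is bounded uniformly in $L$. The reduced density matrices of $A$
therefore form a relatively compact set in the trace norm. Since the von Neumann
entropy is lower semicontinuous in this norm, the bound passes to every limit state.
Part (ii) follows from Theorem~\ref{thm:main} and Lemma~\ref{lem:pressure}(ii).
\end{proof}

\appendix
\section{The pressure}\label{sec:appendix}

The following facts are standard. We include the short proof.

\begin{lemma}\label{lem:pressure}
\begin{enumerate}[(i)]
\item The functions $p_L$ converge locally uniformly to a finite convex function $p$.
\item For every bounded interval $\mathcal I$ and every $\lambda>0$, the sets
$\{\mu\in\mathcal I:\sup_\ell\kappa_L(\mu,\ell)>\lambda\}$ and
$\{\mu\in\mathcal I:\kappa(\mu)>\lambda\}$ have measure at most
$C(d,U,\mathcal I)/\lambda$.
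\end{enumerate}
\end{lemma}

\begin{proof}
Each $p_L$ is a supremum of affine functions, and $0\le p_L(\mu)\le U\rho_*^2/8$ by
\eqref{eq:stability}. In a torus of side length $L'\ge2L$, choose
$\lfloor L'/L\rfloor^d$ disjoint cubes of side length $L$. As a trial state, put a
ground state of the smaller torus into each cube and the vacuum elsewhere. Hops that
leave a cube have expectation zero, because each cube has a definite particle number.
Omitting the periodic edges changes the energy of a cube by at most
$2d\rho_*L^{d-1}$. Hence,
\[
\liminf_{L'\to\infty}p_{L'}(\mu)\ge p_L(\mu)-2d\rho_*/L .
\]
This proves pointwise convergence, which for convex functions is locally uniform.

For (ii), let $f$ be $p$ or $p_L$. Its second derivative is a positive measure, and
\[
f(\mu+\theta)+f(\mu-\theta)-2f(\mu)\le\theta\,f''\bigl([\mu-\theta,\mu+\theta]\bigr).
\]
Thus, on $\mathcal I$, the difference quotients are bounded by twice the
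Hardy--Littlewood maximal function of the restriction of $f''$ to
$\mathcal I+[-3,3]$. The mass of this restriction is bounded independently of $L$,
since $f$ is convex and locally bounded uniformly in $L$. The claim follows from the
weak type $(1,1)$ inequality for the maximal function.
\end{proof}

\end{document}
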